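\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Rema}{Remark}[section]

\newcommand\R{{\mathbb R}}
\newcommand\cF{{\mathcal F}}
\newcommand\cH{{\mathcal H}}
\newcommand\cV{{\mathcal V}}
\newcommand\cD{{\mathcal D}}
\newcommand\cN{{\mathcal N}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\cC{{\mathcal C}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cR{{\mathcal R}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\fg{{\mathfrak g}}
\newcommand\nn{{\mathbf n}}
\newcommand\bq{\overline q}
\newcommand\bu{\overline u}
\newcommand\bU{\overline U}
\renewcommand{\div}{\operatorname{div}}
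\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}
\title{Controllability of a viscous fluid and of immersed solids \\ by means of a single solid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible Navier--Stokes equations with no-slip conditions in a bounded domain of dimension two or three, which contains any number of free rigid bodies. The only control is the motion of one more rigid body: a small disc in dimension two, a thin ring in dimension three. We prove that, in any time and from any state of finite energy, this control can bring the fluid as close as desired to any velocity field, while the free bodies reach exactly prescribed positions and velocities. The size of the control body depends on the data and on the required accuracy.
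\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Presentation of the system}
This paper deals with the control of a viscous fluid, and of the solids that it carries, by stirring. Let $d\in\{2,3\}$, and let $\Omega\subset\R^d$ be a smooth bounded connected open set, filled with a fluid of density $1$ and viscosity $\nu>0$. It contains $N\geq0$ free solids. Their shapes $S_1,\dots,S_N$ are closures of smooth bounded connected open sets, and their densities are constants $\rho_i>0$. A configuration is an $N$-tuple of rigid motions $q=(q_1,\dots,q_N)\in SE(d)^N$. We set
\[
S_i(q):=q_i(S_i),\qquad \cF(q):=\Omega\setminus\bigcup_iS_i(q),
\]
and we let $\rho=\rho_q$ be equal to $\rho_i$ in $S_i(q)$ and to $1$ in $\cF(q)$. We call $\cQ$ the set of those $q$ for which the $S_i(q)$ are disjoint subsets of $\Omega$ and $\cF(q)$ is connected.

We add one more solid $K$, the \emph{stirrer}. If $d=2$, it is a closed disc of radius $a$. If $d=3$, it is the closed $a$-neighborhood of a circle of radius $\ell>a$. We denote by $K(t)$ its position and by $u_K(t,\cdot)$ its rigid velocity field. Extending the fluid velocity $u$ by the velocities of the solids, we have the system
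\begin{equation}\label{e.system}
\left\{\begin{array}{ll}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=0,\quad\div u=0&\text{in }\cF(q(t))\setminus K(t),\\[1mm]
u=0\ \text{ on }\partial\Omega,\qquad u=u_K\ \text{ on }K(t),&u=\dot q_i\circ q_i^{-1}\ \text{ on }S_i(q(t)),\\[1mm]
\displaystyle\frac{d}{dt}\int_{S_i(q)}\rho_i\,u\cdot\varphi=-\int_{\partial S_i(q)}(2\nu Du-p\,\mathrm{Id})\,\nn\cdot\varphi&\text{for each rigid field }\varphi.
\end{array}\right.
\end{equation}
Here $u$ is continuous across the boundaries of the solids, $Du$ is its symmetric gradient, and $\nn$ is the normal pointing out of the fluid. The last line contains Newton's laws. \emph{The control is the motion of $K$.} No external force acts on the fluid or on the free solids, and no fluid enters the domain.

Let us specify the notion of solution. Let $\cH(q)$ be the space of divergence-free fields of $L^2(\Omega)$ which are tangent to $\partial\Omega$ and rigid on each $S_i(q)$, and let $\cV(q):=\cH(q)\cap H^1_0(\Omega)$. A \emph{weak solution} on $[0,t_*]$ consists of a Lipschitz path $q$ in $\cQ$, with $K(t)\subset\cF(q(t))$, and of a field $u\in C_w([0,t_*];L^2)\cap L^2(0,t_*;H^1_0)$, with $u(t)\in\cH(q(t))$, which satisfy the second line of \eqref{e.system} and the two following conditions for all $t$. First,
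\begin{equation}\label{e.weak}
\Big[\int_\Omega\rho u\cdot\varphi\Big]_0^t=\int_0^t\!\!\int_\Omega\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\nu\nabla u:\nabla\varphi
\end{equation}
for each Lipschitz field $\varphi$ such that $\varphi(t)\in\cV(q(t))$ and $\varphi(t)=0$ on $K(t)$. Second, the energy inequality
\begin{equation}\label{e.energy}
\Big[\frac12\int_\Omega\rho|e|^2\Big]_0^t+\nu\int_0^t\!\!\int_\Omega|\nabla e|^2\leq-\int_0^t\!\!\int_\Omega\rho(\partial_tU+u\cdot\nabla U)\cdot e+\nu\nabla U:\nabla e,\qquad e:=u-U,
\end{equation}
holds for one Lipschitz field $U$ such that $U(t)\in\cV(q(t))$ and $U(t)=u_K$ on $K(t)$. It then holds for every such $U$: one applies \eqref{e.weak} to the difference of two of them and uses that $\rho$ is transported by $u$. These are Leray-type solutions, as in \cite{CST,DE}.

The question comes from Dorsz and Glass \cite{DG}. They proved that $N$ point vortices can be steered exactly by moving a single additional vortex. Since point vortices are limits of small solids, they pointed to the problem of controlling immersed solids through another solid. Their theorem has been extended to other singular interactions by Mertz, Nersesyan and Rissel \cite{MNR}, and a counterpart with boundary controls is due to Ammari, Hmidi and Yang \cite{AHY}. These three works concern ordinary differential equations.

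For the Navier--Stokes equations, global controllability has been obtained with boundary controls or with body forces; see for instance \cite{CMS,AS,Shi,NR}. Controls of the same kind are used for fluid--solid systems, both in the local results \cite{BO,IT,BG} and in the results \cite{GKS1,GKS2,Kol} on the motion of the solids. When the control acts on a solid only, the controllability results that we know of concern reduced models. The closest ones are that of C\^indea, Micu, Roven\c{t}a and Tucsnak \cite{CMRT}, for a point mass in a one-dimensional Burgers fluid, and those of \cite{WIGM,SZAM}, for spheres without inertia in a steady Stokes flow. To our knowledge, no controllability result was available for System~\eqref{e.system}, even for $N=0$.

\subsection{Main result}
We describe the placement of the stirrer by its center $h$ and, if $d=3$, by its axis $n\in\mathbb S^2$. We fix a Riemannian distance on $SE(d)^N$.

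\begin{Theo}\label{t.main}
Let $T>0$ and $\varepsilon>0$. Let $q^*\in C^0([0,T];\cQ)$ be a path from $q_0$ to $q_f$. Let $u_0\in\cH(q_0)$, $u_f\in\cH(q_f)$, $h_0\in\cF(q_0)$, $h_f\in\cF(q_f)$ and, if $d=3$, $n_0,n_f\in\mathbb S^2$. Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto a finite-dimensional subspace $E$ of $\cH(q_f)$.

There exists $\delta>0$ such that the following holds for every small enough stirrer, that is, for $a<a_0$ if $d=2$, and for $\ell<\ell_0$ and $a<a_0(\ell)$ if $d=3$. Let $u^0\in\cH(q_0)$ vanish on the initial position of the stirrer and satisfy $\|u^0-u_0\|_{L^2}\leq\delta$. Then there is a $C^\infty$ motion of the stirrer, from rest at $(h_0,n_0)$ to rest at $(h_f,n_f)$, with velocity $O(|\log a|)$, which has the two following properties.
\begin{enumerate}
\item[(i)] All weak solutions of \eqref{e.system} starting from $(q_0,u^0)$ stay uniformly away from collisions up to time $T$. Each one which is defined on $[0,T]$ satisfies
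\[
\|u(T)-u_f\|_{L^2(\Omega)}\leq\varepsilon\quad\text{and}\quad\max_{t\in[0,T]}\dist(q(t),q^*(t))\leq\varepsilon.
\]
\item[(ii)] There is a weak solution on $[0,T]$ starting from $(q_0,u^0)$ such that
\[
q(T)=q_f,\qquad u(T)=u_f\ \text{ on each }S_i(q_f),\qquad\Pi u(T)=\Pi u_f.
\]
\end{enumerate}
\end{Theo}

In particular, for $N=0$, the Navier--Stokes equations with no-slip walls are globally approximately controllable, in arbitrary time, by the motion of one small solid. In dimension two our disc does not rotate, so that the control has two scalar components.

\begin{Rema}
The datum $u^0$ is introduced because the initial velocity has to be compatible with the stirrer. The proof shows that one may take for $u^0$ the orthogonal projection of $u_0$ onto the fields of $\cH(q_0)$ which vanish on $K(0)$. If $u_0$ vanishes near $h_0$, one may take $u^0=u_0$. Uniqueness of weak solutions is never used. Whenever it holds, for instance if $d=2$ and $N=0$, both (i) and (ii) are statements about the unique solution.
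\end{Rema}

\begin{Rema}
The theorem has two limitations. First, the stirrer is chosen after the data, $\varepsilon$ and $E$. We do not know whether one fixed stirrer can achieve every accuracy. Second, the stirrer travels through the whole fluid, so that the result says nothing about controls confined to a given subdomain.
\end{Rema}

A small free solid is known to have no effect on a viscous fluid in the limit where its size vanishes; see for instance \cite{LT}. Our starting point is that the drag on $K$ decays only like $1/|\log a|$. At a speed of order $|\log a|$, the stirrer exerts a force of order one, while its own Reynolds number $a|\log a|$ tends to zero. We move this concentrated force quickly so as to imitate a distributed one.

\subsection{Notations}
The norm of $L^2(\Omega)$ is denoted by $\|\cdot\|$. We fix a smooth function $\zeta:\R\to[0,1]$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,+\infty)$. If $d=2$, vector potentials are scalar, $\curl\Psi=(\partial_2\Psi,-\partial_1\Psi)$, and $x^\perp=(-x_2,x_1)$. The Lie algebra of $SE(d)^N$ is denoted by $\fg$. For a volume-preserving diffeomorphism $X$, we set $X_*u:=(DX\,u)\circ X^{-1}$ and $X^*:=(X^{-1})_*$. These maps preserve the condition $\div u=0$.

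A rigid field is the curl of a polynomial. Multiplying this polynomial by a cutoff, we obtain a smooth divergence-free field which is supported near a given solid and is unchanged on a neighborhood of it. We call such a field an \emph{extension} of the rigid field.

For $q\in\cQ$, we let $\cD(q)$ be the space of divergence-free fields of $C_c^\infty(\Omega)$ which are rigid on a neighborhood of each $S_i(q)$. We let $\cN(q)\subset\cH(q)$ be the $L^2$ closure of $\curl C_c^\infty(\cF(q))$. We use three classical facts.
\begin{enumerate}
\item[(F1)] The space $\cD(q)$ is dense in $\cH(q)$ and in $\cV(q)$. After subtracting extensions, this is the usual density of compactly supported divergence-free fields \cite{Temam}.
\item[(F2)] The orthogonal complement of $\cN(q)$ in $\cH(q)$ is $\cK(q):=\{k\in\cH(q):\curl k=0\text{ in }\cF(q)\}$. It is spanned by the gradients of the Kirchhoff potentials, extended by the corresponding rigid fields, and by the tangent harmonic fields of $\cF(q)$. It is finite-dimensional, its elements are smooth up to the boundary in $\cF(q)$, and it depends smoothly on $q$.
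\item[(F3)] The map $\curl:H^1_0(\cF(q))\to\cN(q)$ is onto, and hence has a bounded right inverse. For $d=2$ this is Poincar\'e's inequality. For $d=3$ it follows from the closedness of the range \cite{CM}.
\end{enumerate}

\subsection{Organization of the paper}
The proof of Theorem~\ref{t.main} has two parts, arranged as in \cite{DG}.

In Section~\ref{s.force}, we treat an auxiliary problem in which the control is a force $\curl\Psi$ supported inside the fluid. We construct reference trajectories and prove a stability estimate around them. The main point is that the error due to cutting off the force near the solids is much smaller than the width of the cutoff. This is what later keeps the stirrer away from the solids.

In Section~\ref{s.single}, we replace the force by a single oscillating solid, in the spirit of Filippov's relaxation \cite{Fil}. This gives approximate controllability. We then pass to exact controllability by Brouwer's theorem, as in \cite{GR,DG}. The logarithmic correctors are of the type used for perforated domains \cite{All} and for small solids \cite{LT}. The comparison of two fluid--solid systems through a change of variables is also classical; see \cite{GS}.

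\section{Controllability by means of a distributed force}\label{s.force}

\subsection{A family of reference trajectories}
In view of the topological argument, we aim at a whole family of targets. Enlarging $E$, we may assume that for $u\in\cH(q_f)$, the projection $\Pi u$ determines $u$ on the solids. Let
\[
\Lambda:=\{\lambda=(\lambda_1,\lambda_2)\in\fg\times E\ :\ |\lambda|:=\max(|\lambda_1|,\|\lambda_2\|)\leq1\},\qquad R_2:=\varepsilon/2.
\]
By (F1), there is an affine map $\lambda_2\mapsto u^\lambda\in\cD(q_f)$ such that
\begin{equation}\label{e.targets}
\|u^\lambda-u_f-R_2\lambda_2\|\leq R_2/8\quad\text{for }\lambda\in\Lambda.
\end{equation}
We set $q^\lambda:=e^{R_1\lambda_1}q_f$, where $R_1>0$ is so small that $u^\lambda\in\cD(q^\lambda)$ for all $\lambda\in\Lambda$.

Most objects below depend on $\lambda$. We usually omit it from the notation. Smoothness always includes smoothness in $\lambda$, and all estimates are uniform in $\lambda$. For a path $q$ and a Lipschitz field $U$, we set, at each time,
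\[
\cR_{q,U}(\varphi):=\int_\Omega\rho_q(\partial_tU+U\cdot\nabla U)\cdot\varphi+\nu\nabla U:\nabla\varphi,\qquad
\cL U(\varphi):=\int_\Omega\rho_q\,\partial_tU\cdot\varphi+\nu\nabla U:\nabla\varphi.
\]

\begin{Lemm}\label{l.ref}
If $R_1$ is small enough, there exist $\bq$, $\Phi$, $\bu$ and $f$ with the following properties.
\begin{enumerate}
\item[(a)] The path $\bq:[0,T]\to\cQ$ is smooth, goes from $q_0$ to $q^\lambda$, and stays within $\varepsilon/2$ of $q^*$.
\item[(b)] The maps $\Phi_t$ form a smooth family of volume-preserving diffeomorphisms of $\overline\Omega$, with $\Phi_0=\mathrm{Id}$, which carry $S_i(q_0)$ rigidly along $\bq$. One has $\Phi_t(h_0)=h_0$ for $t$ near $0$, and $\Phi_t(y_f)=h_f$ for $t$ near $T$, where $y_f\in\cF(q_0)$ does not depend on $\lambda$.
\item[(c)] The field $\bu$ is Lipschitz in $(t,x)$ and smooth up to the boundary in the fluid. One has $\bu(t)\in\cV(\bq(t))$, and $\bu$ is the velocity of $\bq$ on the solids. The field $\bu(0)$ does not depend on $\lambda$, and
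\[
u_0-\bu(0)\in\cN(q_0),\qquad\|\bu(T)-u^\lambda\|\leq R_2/8.
\]
\item[(d)] One has $f(t)\in\cN(\bq(t))$, the map $(\lambda,t)\mapsto f(t)\in L^2(\Omega)$ is continuous, and
\begin{equation}\label{e.ref}
\cR_{\bq,\bu}(\varphi)=\int_\Omega f\cdot\varphi\quad\text{for all }\varphi\in\cV(\bq(t)).
\end{equation}
\end{enumerate}
\end{Lemm}

\begin{proof}
We first ignore (d). We then obtain it by adjusting the shear stress on the boundary.

\step{1. The motion of the solids.}
Approximate $q^*$ by a smooth path which is constant near $0$ and near $T$. Modify it in a chart, on two short intervals $[0,s_0]$ and $[T-s_0,T]$, so that its initial velocity is given by $u_0$, its endpoint is $q^\lambda$, and its final velocity is given by $u^\lambda$. For $s_0$ and $R_1$ small, this gives (a). The path does not depend on $\lambda$ for $t\leq T-s_0$, and the solids stay away from $h_0$ for $t\leq s_0$ and from $h_f$ for $t\geq T-s_0$.

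Let $u^e$ be an extension of their velocities. We take it independent of $\lambda$ for $t\leq T-s_0$, and with support so close to the solids that it also avoids $h_0$ and $h_f$ on these two intervals. Its flow $\Phi$ satisfies (b).

By (F1), the projection of $\cD(q_0)$ onto the finite-dimensional space $\cK(q_0)$ is onto. Hence there is $v_0\in\cD(q_0)$ such that $u_0-v_0\in\cN(q_0)$. The fields $v_0-u^e(0)$ and $u^\lambda-u^e(T)$ vanish near the solids. Therefore, for small $s_1$, the field
\[
u^\flat(t):=u^e(t)+\zeta(t/s_1)\,(v_0-u^e(0))+\zeta((T-t)/s_1)\,(u^\lambda-u^e(T))
\]
belongs to $\cD(\bq(t))$, is the velocity of $\bq$ on the solids, and goes from $v_0$ to $u^\lambda$.

\step{2. Reduction to finitely many conditions.}
Write $\cF=\cF(\bq(t))$. For $\varphi\in\cH(\bq(t))$, let $\varphi_s$ be its trace on $\partial\cF$ from the side of the solids, with $\varphi_s=0$ on $\partial\Omega$. Let $\bu(t)\in\cV(\bq(t))$ be smooth up to the boundary in $\cF$. Since $\int\nabla\bu:\nabla\varphi=2\int D\bu:D\varphi$, we have for $\varphi\in\cV(\bq(t))$
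\begin{equation}\label{e.Rext}
\cR_{\bq,\bu}(\varphi)=\int_\Omega\rho(\partial_t\bu+\bu\cdot\nabla\bu)\cdot\varphi-\nu\int_\cF\Delta\bu\cdot\varphi+2\nu\int_{\partial\cF}(D\bu\,\nn)\cdot\varphi_s.
\end{equation}
The right-hand side is a continuous linear form on $\cH(\bq(t))$. If it vanishes on $\cK(\bq(t))$, then \eqref{e.ref} holds, where $f$ is the projection of $(\partial_t\bu+\bu\cdot\nabla\bu-\nu\Delta\bu)1_\cF$ onto $\cN(\bq(t))$. This $f$ is continuous in $(\lambda,t)$: after pulling back by $\Phi_t$, one projects onto the fixed space $\cN(q_0)$ for a continuously varying scalar product.

\step{3. Solving these conditions.}
For $k\in\cK(\bq(t))$, let $[k]:=k_s-k|_{\cF}$ on $\partial\cF$. This is a tangent field. Suppose that $[k]=0$. Then $k$, extended by zero outside $\Omega$, is divergence-free and curl-free in the connected set $\R^d\setminus\bigcup S_i(\bq)$. It is thus harmonic there, so that it vanishes there. Then $k_s=0$ too, and $k=0$. Consequently, if $(k_j)$ is a basis of $\cK(\bq(t))$ depending smoothly on $(\lambda,t)$, the matrix $M_{ij}:=\int_{\partial\cF}[k_i]\cdot[k_j]$ is positive definite.

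Let $\mathfrak d:=\dist(\cdot,\partial\cF)$. Extend $[k_j]\times\nn$ near $\partial\cF$ so that it is constant along normals. For small $\kappa>0$, set
\[
m_j:=\curl\Big(\tfrac12\mathfrak d^2\,\zeta(\mathfrak d/\kappa)\,[k_j]\times\nn\Big)\ \text{ in }\cF,\qquad m_j:=0\ \text{ in the solids}.
\]
Then $m_j\in\cN(\bq(t))$, and on $\partial\cF$ we have $m_j=0$ and $2Dm_j\,\nn=\partial_\nn m_j=[k_j]$. Moreover $|m_j|\leq C\kappa$, $|\nabla m_j|+|\partial_tm_j|\leq C$, and the support of $m_j$ has volume $O(\kappa)$.

We look for $\bu=u^\flat+\sum_j\alpha_j(t)m_j$ and take $\varphi=k_i$ in \eqref{e.Rext}. The derivatives $\dot\alpha_j$ disappear, because $\int m_j\cdot k_i=0$. Since $\Delta k_i=0$ in $\cF$, Green's formula gives
\[
-\int_\cF\Delta m_j\cdot k_i+2\int_{\partial\cF}(Dm_j\,\nn)\cdot(k_i)_s=M_{ij}.
\]
The conditions of Step 2 thus take the form $\nu M\alpha+Q_\kappa(\alpha)=\alpha^\flat$. Here $\alpha^\flat$ depends only on $u^\flat$, and $Q_\kappa$ is a polynomial of degree two whose coefficients are $O(\kappa)$. For small $\kappa$, the contraction principle gives a solution $\alpha$ which is smooth in $(\lambda,t)$ and bounded independently of $\kappa$. The resulting field $\bu$ does not depend on $\lambda$ near $t=0$. Finally $\|\bu(T)-u^\lambda\|=O(\kappa^{3/2})$, so that (c) holds once $\kappa$ is fixed small enough.
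\end{proof}

\subsection{A stability estimate}
We write the actual configuration as $q(t)=e^{\gamma(t)}\bq(t)$, with $\gamma(t)\in\fg$. For $|\gamma|\leq\gamma_0$, with $\gamma_0$ small, let $X(t,\gamma)$ be the time-one flow of an extension of the rigid fields $\gamma_i$ from the solids $S_i(\bq(t))$. We choose the extension linear in $\gamma$ and smooth in $(\lambda,t)$. Then $X(t,\gamma)$ preserves volume, is equal to $e^{\gamma_i}$ on $S_i(\bq(t))$, and satisfies $X(t,0)=\mathrm{Id}$. We set
\[
\bU(t):=X(t,\gamma(t))_*\bu(t)\in\cV(q(t)).
\]

\begin{Prop}\label{p.stab}
There is a constant $C_0\geq1$, depending only on the objects of Lemma~\ref{l.ref}, with the following property. Consider any stirrer, any motion of it, and a weak solution on $[0,t_*]\subset[0,T]$ such that $\gamma(0)=0$, $|\gamma|\leq\gamma_0$ and $|\dot\gamma|\leq1$. Let $\eta\in(0,1]$. Let $W$ be a Lipschitz field such that
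\begin{gather}
W(t)\in\cV(q(t)),\qquad\bU+W=u_K\ \text{ on }K(t),\label{e.W1}\\
\|W\|_{L^4(0,t_*;L^6)}+\sup_t\|W(t)\|_{L^2(\bigcup S_i(q(t)))}\leq\eta,\label{e.W2}\\
\Big|\cL W(\varphi)+\int_\Omega f\cdot\varphi\Big|\leq\mathfrak r(t)\|\nabla\varphi\|,\qquad\|\mathfrak r\|_{L^2(0,t_*)}\leq\eta,\label{e.W3}
\end{gather}
where \eqref{e.W3} is required for the $\varphi\in\cV(q(t))$ which vanish on $K(t)$. If $\|u(0)-\bu(0)-W(0)\|\leq\eta$, then
\[
|\gamma|+|\dot\gamma|+\|u-\bu-W\|\leq C_0\eta\quad\text{on }[0,t_*].
\]
\end{Prop}

\begin{proof}
Set $U:=\bU+W$ and $e:=u-U$. The constants $C$ below depend only on the objects of Lemma~\ref{l.ref}.

\step{1. The residual of $\bU$.}
Write $X=X(t,\gamma(t))$. The maps $X-\mathrm{Id}$ and $\partial_tX$ are respectively $O(|\gamma|)$ and $O(|\gamma|+|\dot\gamma|)$, together with their space derivatives. Since $\bu$ is Lipschitz, the differences
\[
\bU\circ X-\bu,\qquad(\nabla\bU)\circ X-\nabla\bu,\qquad(\partial_t\bU)\circ X-\partial_t\bu
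\]
are $O(|\gamma|+|\dot\gamma|)$ in $L^\infty$. For $\varphi\in\cV(q(t))$, the field $\tilde\varphi:=X^*\varphi$ belongs to $\cV(\bq(t))$, and
\[
\|\varphi\circ X-\tilde\varphi\|+\|(\nabla\varphi)\circ X-\nabla\tilde\varphi\|+\|\tilde\varphi-\varphi\|\leq C|\gamma|\,\|\nabla\varphi\|.
\]
For the last term, one joins $X$ to the identity by the maps $X(t,s\gamma)$. We change variables in $\cR_{q,\bU}(\varphi)$, note that $\rho_q\circ X=\rho_{\bq}$, and apply \eqref{e.ref} to $\tilde\varphi$. This gives
\begin{equation}\label{e.resU}
\Big|\cR_{q,\bU}(\varphi)-\int_\Omega f\cdot\varphi\Big|\leq C(|\gamma|+|\dot\gamma|)\|\nabla\varphi\|.
\end{equation}

\step{2. The nonlinear terms.}
In the terms which contain $\nabla W$, we write $\rho=1+(\rho-1)$. For the first part we integrate by parts in $\Omega$. The second part is supported in the solids, where $W$ is rigid, so that $|\nabla W|\leq C\|W\|_{L^2(\bigcup S_i)}$ there. With \eqref{e.W3} and \eqref{e.resU}, and since $e=0$ on $K(t)$, we obtain
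\begin{align*}
|\cR_{q,U}(e)|&\leq C\big(|\gamma|+|\dot\gamma|+\mathfrak r+\|W\|+\|W\|_{L^4}^2\big)\|\nabla e\|,\\
\Big|\int_\Omega\rho(e\cdot\nabla U)\cdot e\Big|&\leq C\|e\|^2+\|W\|_{L^6}\|e\|_{L^3}\|\nabla e\|\leq C\big(1+\|W\|_{L^6}^4\big)\|e\|^2+\frac\nu4\|\nabla e\|^2.
\end{align*}

\step{3. Conclusion.}
On $S_i(q)$, the field $u-\bU$ is the rigid field $\big(\frac d{dt}e^{\gamma_i}\big)\circ e^{-\gamma_i}$. Hence $|\dot\gamma|\leq C(\|e\|+\eta)$. The right-hand side of \eqref{e.energy} is the time integral of $-\cR_{q,U}(e)-\int\rho(e\cdot\nabla U)\cdot e$. It follows that $Z:=\|e\|^2+|\gamma|^2$ satisfies
\[
Z(t)\leq C\eta^2+C\int_0^t\big(1+\|W\|_{L^6}^4\big)Z\,ds.
\]
We conclude by Gr\"onwall's lemma, \eqref{e.W2} and the bound $\|\bU-\bu\|\leq C|\gamma|$.
\end{proof}

\subsection{Localization of the force}\label{s.loc}
We now move the force away from the boundary and take the initial datum into account. Let $\cF_0:=\cF(q_0)$. Since $X(t,\gamma)$ moves points by $O(|\gamma|)$, there is $C_1>0$ such that
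\[
y\in\cF_0\ \text{ and }\ \dist(y,\partial\cF_0)>C_1|\gamma|\quad\Longrightarrow\quad\Phi_t(y)\in\cF(e^\gamma\bq(t)).
\]
For $\delta_1>0$, let $\vartheta(t):=2\delta_1t/(\delta_1+t)$, so that $\min(t,\delta_1)\leq\vartheta(t)<2\delta_1$. We introduce
\[
\cO:=\{(\lambda,t,\Phi_t(y))\ :\ y\in\cF_0,\ \dist(y,\partial\cF_0)>C_1\vartheta(t)\}.
\]
This set is relatively open in $\Lambda\times[0,T]\times\R^d$. Any compact subset of $\cO$ stays at a positive distance from $\partial\cF(e^{\gamma}\bq(t))$, uniformly for $|\gamma|\leq\min(t,\delta_1)$.

\step{1. The force $f$.}
Apply the right inverse of (F3) to $\Phi_t^*f(t)\in\cN(q_0)$, and push the result forward as a $(d-2)$-form. We get $f=\curl\Psi^*$, where the pull-backs of $\Psi^*$ form a compact subset of $H^1_0(\cF_0)$. By Hardy's inequality, their $L^2$ norms on $\{\dist(y,\partial\cF_0)<s\}$ are $o(s)$, uniformly as $s\to0$. Cutting off and regularizing, we find a smooth $\Psi_1$, compactly supported in $\cO\cap\{0<t<T\}$, such that
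\[
\|\Psi^*-\Psi_1\|_{L^2((0,T)\times\Omega)}=o(\delta_1)\quad\text{as }\delta_1\to0.
\]
The constant $C_0$ does not depend on $\delta_1$. We may therefore fix $\delta_1$ so that
\begin{equation}\label{e.eta}
\|\Psi^*-\Psi_1\|_{L^2((0,T)\times\Omega)}\leq\frac\eta8,\quad\text{where}\quad\eta:=\frac{\delta_1}{2C_0}.
\end{equation}
We also take $\delta_1$ small with respect to $\varepsilon$, $R_1$, $R_2$, $\gamma_0$, $\dist(y_f,\partial\cF_0)$ and the other objects of Lemma~\ref{l.ref}. The number $\delta$ of Theorem~\ref{t.main} is $\delta:=\eta/8$.

\step{2. The initial datum.}
By Lemma~\ref{l.ref}(c), there is $\Psi_0\in C_c^\infty(\cF_0)$ such that
\begin{equation}\label{e.init}
\|u_0-\bu(0)-\curl\Psi_0\|\leq\eta/16.
\end{equation}
Let $m^0(t):=\zeta(t/\tau)\curl\Psi_0$. We fix $\tau\in(0,T)$ so small that $\zeta(t/\tau)\Psi_0$ is compactly supported in $\cO$ and
\begin{equation}\label{e.m0}
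\|m^0\|_{L^4(0,T;L^6)}+\nu\|\nabla m^0\|_{L^2(0,T;L^2)}\leq\eta/8.
\end{equation}
Set $\Psi:=\Psi_1+\tau^{-1}\zeta'(t/\tau)\Psi_0$. This potential is smooth and compactly supported in $\cO\cap\{0<t<T\}$. If $|\gamma(t)|\leq\min(t,\delta_1)$, then for $\varphi\in\cV(q(t))$ we have
\begin{equation}\label{e.force}
\Big|\cL m^0(\varphi)+\int_\Omega f\cdot\varphi-\int_\Omega\curl\Psi\cdot\varphi\Big|\leq\mathfrak r_0(t)\|\nabla\varphi\|,\qquad\|\mathfrak r_0\|_{L^2(0,T)}\leq\eta/4.
\end{equation}
Thus $\bU+m^0$ is an approximate solution of the system driven by the force $\curl\Psi$. It remains to produce this force with the stirrer.

\section{Reduction to a single control solid}\label{s.single}
We set $L:=|\log a|$ and $\sigma:=L^{-2}$. If $d=2$, the length $\ell>0$ is an auxiliary parameter. The constants may now depend on all the objects of Section~\ref{s.force} and on $\ell$, but not on $a$. The symbol $o(1)$ refers to the limit $a\to0$.

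\subsection{A single oscillating control}

\step{1. A path which scans the fluid.}
For $\delta_2>0$, let
\[
G_t:=\{y\in\cF_0\ :\ \dist(y,\partial\cF_0)>C_1\vartheta(t)+\delta_2\}.
\]
Since $\delta_1$ is small, we can fix $\delta_2$ so that $G_t$ is connected, its volume $|G_t|$ is smooth in $t$, and $\Psi(t)$ is supported in $\Phi_t(G_t)$. We also require that $h_0\in G_t$ for $t$ near $0$ and that $y_f\in G_T$. We take $\ell$ so small that the compact set
\[
\cC:=\{(\lambda,t,x)\ :\ \dist(x,\Phi_t(G_t))\leq2\ell\}
\]
is contained in $\cO$.

There are smooth paths $t\mapsto(y_j(t),n_j(t))\in G_t\times\mathbb S^2$, equal to $(h_0,n_0)$ near $0$ and to $(y_f,n_f)$ near $T$, such that, as $j\to\infty$,
\[
dt\,\delta_{(y_j(t),n_j(t))}\ \rightharpoonup\ dt\otimes(\text{uniform probability on }G_t\times\mathbb S^2).
\]
To see this, cut $[0,T]$ into $j$ equal intervals, and use the first and the last one to reach the prescribed ends. For each other interval $I$, split $G_{\sup I}\times\mathbb S^2$ into cells of diameter at most $1/j$. Stay at one point of each cell for a time proportional to its measure, and spend a fraction $1/j$ of $I$ on the transitions. If $d=2$, the component $n_j$ is omitted.

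We let $j=j(a)$ tend to infinity so slowly that the $C^2$ norm of the path is at most $\log L$. We write $n:=n_j$ and $\xi(t):=\Phi_t(y_j(t))$.

\step{2. A force carried by a circle.}
Let $\Gamma(t)$ be the positively oriented circle of center $\xi(t)$, radius $\ell$ and, if $d=3$, axis $n(t)$. We define the bounded function
\[
c(t):=\frac{|G_t|}{\pi\ell^2}\,\Psi(t,\xi(t))\ \text{ if }d=2,\qquad c(t):=\frac{3|G_t|}{\pi\ell^2}\,\Psi(t,\xi(t))\cdot n(t)\ \text{ if }d=3.
\]
By Stokes' formula and since $\Phi_t$ preserves volume, we have for every smooth $\varphi$
\begin{equation}\label{e.circles}
\int_0^Tc(t)\oint_{\Gamma(t)}\varphi\cdot dx\,dt\ \longrightarrow\ \int_0^T\!\!\int_\Omega f_\ell\cdot\varphi,\qquad f_\ell:=\curl\Psi_\ell.
\end{equation}
If $d=2$, $\Psi_\ell(t,x)$ is the mean of $\Psi(t,\cdot)$ on the disc of center $x$ and radius $\ell$. If $d=3$, it is the mean of $3(\Psi\cdot n)n$ on the disc with this center and radius and with axis $n$, averaged over $n\in\mathbb S^2$. In both cases $\Psi_\ell$ is smooth, is supported in $\cC$, and tends uniformly to $\Psi$ as $\ell\to0$. We fix any $\ell$ small enough to have
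\begin{equation}\label{e.ell}
\|\Psi-\Psi_\ell\|_{L^2((0,T)\times\Omega)}\leq\eta/8.
\end{equation}

\step{3. The control in dimension two.}
The disc runs quickly along $\Gamma(t)$, without rotating. Let $\beta\in C_c^\infty((0,T);[0,1])$ be equal to $1$ at all times where $\Psi(t)\neq0$, and let $\omega(\theta):=(\cos\theta,\sin\theta)$. We set
\[
A:=\frac{\log(\sigma/a)-1/2}{4\pi\nu},\qquad\theta(t):=2\pi A\int_0^tc,\qquad h(t):=\xi(t)+\ell\beta(t)\,\omega(\theta(t)).
\]
Then
\[
u_K=\dot h=u_s+AF,\quad\text{where}\quad u_s:=\dot\xi+\ell\dot\beta\,\omega(\theta)\ \text{ and }\ F:=2\pi\ell c\,\omega(\theta)^\perp.
\]

\step{4. The control in dimension three.}
We let $K(t)$ be the $a$-neighborhood of $\Gamma(t)$, and we spin this ring quickly about its axis. With $A:=\log(\sigma/a)/(2\pi\nu)$, its velocity is
\[
u_K=u_s+\frac{Ac}\ell\,n\times(x-\xi),\quad\text{where}\quad u_s:=\dot\xi+(n\times\dot n)\times(x-\xi).
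\]

In both cases the motion is smooth in $(\lambda,t)$, stays in $\cC$, and starts and ends at rest at the required placements. Moreover $|u_K|\leq CL$ and $|u_s|\leq C\log L$. We call \emph{core} the point $h(t)$ if $d=2$ and the circle $\Gamma(t)$ if $d=3$. The distance to the core is denoted by $r$, so that $K(t)=\{r\leq a\}$.

\subsection{Approximate controllability}
\subsubsection{Statements}
\begin{Theo}\label{t.approx}
Let $a$ be small enough, let $\lambda\in\Lambda$, and let $u^0$ be as in Theorem~\ref{t.main}. For the control above, each weak solution on an interval $[0,t_*]\subset[0,T]$ which starts from $(q_0,u^0)$ satisfies $q=e^\gamma\bq$, with
\[
|\gamma|+|\dot\gamma|\leq\delta_1/2\ \text{ on }[0,t_*],\qquad\text{and}\qquad\|u(T)-\bu(T)\|\leq\delta_1\ \text{ if }t_*=T.
\]
\end{Theo}

The proof relies on the construction of a corrector. We say that $\gamma\in C^1([0,t_*];\fg)$ is \emph{admissible} if $\gamma(0)=0$, $|\gamma|\leq\delta_1$ and $|\dot\gamma|\leq1$. In this case $|\gamma(t)|\leq\min(t,\delta_1)$, so that fields supported in $\cO$ vanish on the solids. All the estimates below are uniform over admissible paths.

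\begin{Prop}\label{p.corr}
Let $a$ be small enough. For each $\lambda\in\Lambda$ and each admissible $\gamma$, there is a Lipschitz field $W$ which satisfies \eqref{e.W1}--\eqref{e.W3}, with $q=e^\gamma\bq$ and with $\eta$ given by \eqref{e.eta}. Moreover
\[
\|u_0-\bu(0)-W(0)\|\leq\eta/8,\qquad\text{and}\qquad\|W(T)\|\leq\delta_1/2\ \text{ if }t_*=T.
\]
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{t.approx}]
Since $u$ is weakly continuous, the velocities of the solids are continuous, and $\gamma$ is of class $C^1$ as long as it is small. We have $\gamma(0)=0$. Since $u_0=\bu(0)$ on the solids, we also have $|\dot\gamma(0)|\leq C\delta<1$.

On any interval $[0,t]$ where $\gamma$ is admissible, Propositions~\ref{p.corr} and~\ref{p.stab} give
\[
|\gamma|+|\dot\gamma|+\|u-\bu-W\|\leq C_0\eta=\delta_1/2.
\]
By continuous induction, $\gamma$ is admissible on $[0,t_*]$, and the result follows.
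\end{proof}

Note that $\bu(0)+W(0)$ belongs to $\cH(q_0)$, vanishes on $K(0)$, and lies within $\delta$ of $u_0$. This justifies the choice of $u^0$ indicated after Theorem~\ref{t.main}.

\subsubsection{The force exerted by the stirrer}
\begin{Lemm}\label{l.drag}
There exist a Lipschitz divergence-free field $w$ and a smooth field $b$, both supported in $\{r\leq\sigma\}$ and vanishing for $t$ near $0$ and $T$, with the following properties.
\begin{enumerate}
\item[(a)] One has $w=u_K-u_s$ on $K(t)$, and $\sup_t\|w(t)\|_{L^6}=o(1)$.
\item[(b)] For each divergence-free $\varphi\in H^1_0(\Omega)$ vanishing on $K(t)$, one has $|\cL w(\varphi)+\int b\cdot\varphi|\leq o(1)\|\nabla\varphi\|$.
\item[(c)] One has $|\nabla^kb|\leq C_k\sigma^{-2-k}$ for all $k\geq0$, and $\mu:=b-f_\ell$ tends weakly to $0$ as a measure on $[0,T]\times\overline\Omega$.
\end{enumerate}
\end{Lemm}

The support of $b(t)$ has volume $O(\sigma^2)$, so that $\mu$ is bounded in $L^\infty(0,T;L^1)$. Hence the convergence in (c) also holds on subintervals of $[0,T]$. It is uniform with respect to the subinterval and to compact families of continuous test functions. We shall use this repeatedly.

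\begin{proof}
\textbf{1. Dimension two.} We take $h(t)$ as the origin. Let
\[
g(r):=\frac1{4\pi\nu}\Big(\log\frac\sigma r-\frac{a^2}{2r^2}\Big)\ \text{ for }r\geq a,\qquad g(r):=A\ \text{ for }r\leq a.
\]
As $g(a)=A$ and $g'(a)=0$, this function is of class $C^{1,1}$. We set
\[
w:=\curl\big(\zeta(r/\sigma)\,g(r)\,F^\perp\!\cdot x\big),\qquad\pi_w:=\zeta(r/\sigma)\frac{F\cdot x}{2\pi r^2}.
\]
Then $w=AF$ on $K(t)$, and $|w|\leq C(1+\log(\sigma/r))$ for $r\leq\sigma$. Hence $\|w\|_{L^p}\leq C\sigma^{2/p}$ for $p<\infty$, which gives (a).

For $a<r<\sigma/2$, the pair $(w,\pi_w)$ is the sum of the Stokeslet of force $F$, of a constant and of a potential dipole. It therefore solves the homogeneous Stokes equations there. We define $b:=\nu\Delta w-\nabla\pi_w$ for $r>a$, and $b:=0$ on $K(t)$. This field is smooth, is supported in $\{\sigma/2\leq r\leq\sigma\}$, and satisfies the bounds of (c) by scaling.

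The truncated Stokeslet alone is a compactly supported solution of the Stokes equations, whose right-hand side is $F\delta_0$ minus its contribution to $b$. This right-hand side has zero integral. Hence $\int b\,dx=F+O(a^2/\sigma^2)$.

For $\varphi$ as in (b), an integration by parts outside $K(t)$ gives $\nu\int\nabla w:\nabla\varphi=-\int b\cdot\varphi$. The field $\partial_tw$ is the sum of $-\dot h\cdot\nabla w$ and of the field obtained by replacing $F$ with $\dot F$. As $|\dot h|+|\dot F|\leq CL$, we get $|\int\partial_tw\cdot\varphi|\leq CL\sigma\|\nabla\varphi\|$. This proves (b).

Finally, let $\varphi$ be smooth and let $H(t,\xi,\theta):=2\pi\ell\,\omega(\theta)^\perp\cdot\varphi(t,\xi+\ell\omega(\theta))$. Then $\int b\cdot\varphi\,dx=cH+o(1)$. The mean of $H$ with respect to $\theta$ is the circulation of $\varphi$, so that $H=\oint_\Gamma\varphi\cdot dx+\partial_\theta\tilde H$, with $\tilde H$ smooth and periodic in $\theta$. Along the motion,
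\[
c\,\partial_\theta\tilde H=\frac1{2\pi A}\Big(\frac{d\tilde H}{dt}-\partial_t\tilde H-\dot\xi\cdot\nabla_\xi\tilde H\Big),
\]
and the time integral of this term is $O(L^{-1}\log L)$. Thus (c) follows from \eqref{e.circles}.

\step{2. Dimension three.} We set
\[
g(r):=\frac{\zeta(r/\sigma)}{2\pi\nu}\log\frac\sigma{\max(r,a)},\qquad w:=\frac c\ell\,g(r)\,n\times(x-\xi).
\]
This field is azimuthal and axisymmetric, hence divergence-free. Again $\|w\|_{L^p}\leq C\sigma^{2/p}$, and (a) holds.

For $r>a$, let $B:=\nu(g''+g'/r)$, and let $B:=0$ for $r\leq a$. This function is supported in $[\sigma/2,\sigma]$ and satisfies $\int B\,2\pi r\,dr=1$. We set $b:=\frac c\ell B(r)\,n\times(x-\xi)$. In cylindrical coordinates, one finds that $\nu\Delta w=b+O(|g'(r)|)$ for $r>a$. The remainder is bounded by $Cr^{-1}1_{r\leq\sigma}$. It tends to $0$ in $L^{3/2}$, hence in $H^{-1}$.

The field $g(r)\,n\times(x-\xi)$ is carried by the rigid velocity $u_s$. Since $|\dot c|+|u_s|+|\nabla u_s|\leq C\log L$, we get $|\int\partial_tw\cdot\varphi|\leq C\sigma\log L\,\|\nabla\varphi\|$. This proves (b). Finally $\int b\cdot\varphi\,dx=c\oint_\Gamma\varphi\cdot dx+O(\sigma)$ for smooth $\varphi$, and (c) follows from \eqref{e.circles}.
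\end{proof}

\subsubsection{The response to the oscillating part of the force}
The field $\mu$ tends to zero only weakly, and it is not bounded in $H^{-1}$. The next two lemmas remove it from the equation.

\begin{Lemm}\label{l.heat}
There exist a smooth divergence-free field $v$, supported in a fixed compact subset of $\cO$, and a smooth matrix kernel $\cG(\lambda,t,y;x)$ independent of $a$, with the following properties.
\begin{enumerate}
\item[(a)] One has $v(0)=0$ and $\sup_t\|v(t)\|_{L^6}=o(1)$.
\item[(b)] On $\cC$, one has $|v|\leq CL^{1/4}$, and $|\nabla^kv|+|\partial_t\nabla^kv|\leq L^{C_k}$ for all $k\geq0$.
\item[(c)] Let $f^\sharp(t,x):=\int\cG(\lambda,t,y;x)\mu(t,y)\,dy$. For each divergence-free $\varphi\in H^1_0(\Omega)$,
\[
\Big|\cL v(\varphi)-\int_\Omega(\mu+f^\sharp)\cdot\varphi\Big|\leq o(1)\|\nabla\varphi\|.
\]
\end{enumerate}
\end{Lemm}

\begin{proof}
\textbf{1. In the whole space.} Let $\mathbb P$ be the Leray projector of $\R^d$, and set
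\[
v^0(t):=\int_0^te^{\nu(t-s)\Delta}\,\mathbb P\mu(s)\,ds.
\]
We have $|\mu|\leq C\sigma^{-2}$, $\|\mu(s)\|_{L^1}\leq C$, and $\int_{B(x,R)}|\mu(s)|\leq CR^{d-2}$ for all balls. Hence, for $0<t\leq T$, the field $e^{\nu t\Delta}\mu(s)$ is bounded by $C$ in $L^1$ and by $C/(t+\sigma^2)$ in $L^\infty$. By interpolation and since $\mathbb P$ is bounded on $L^p$, we get for $1<p<\infty$
\begin{equation}\label{e.heat}
\|e^{\nu t\Delta}\mathbb P\mu(s)\|_{L^p}\leq C_p(t+\sigma^2)^{-1+1/p}.
\end{equation}

Take $p=6$. The contribution to $v^0(t)$ of the times $s\geq t-s_0$ is $O(s_0^{1/6})$ in $L^6$. For fixed $s_0>0$, the rest is the integral of $\mu$ against a compact family of smooth kernels, and tends to $0$ uniformly on $[0,T]\times\overline\Omega$. Thus $\sup_t\|v^0(t)\|_{L^6(\Omega)}=o(1)$.

Now take $p=16$, and use that $e^{\nu t\Delta}$ maps $L^{16}$ to $L^\infty$ with norm $Ct^{-d/32}$. Since $(t+\sigma^2)^{-15/16}\leq\sigma^{-1/8}t^{-7/8}$, we obtain
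\[
\|v^0(t)\|_{L^\infty}\leq C\sigma^{-1/8}\int_0^Ts^{-d/32-7/8}\,ds\leq CL^{1/4}.
\]
Finally, each $H^k$ norm of $\mu(s)$ is bounded by a power of $L$. The same is then true of $v^0$ and of $\partial_tv^0$.

\step{2. Localization.} Let
\[
\Sigma:=\curl(-\Delta)^{-1}\mu,\qquad P:=\Delta^{-1}\div\mu,\qquad\psi^0(t):=\int_0^te^{\nu(t-s)\Delta}\Sigma(s)\,ds.
\]
Then $\curl\Sigma=\mu-\nabla P$ and $v^0=\curl\psi^0$. Let $\chi(\lambda,t,x)$ be smooth, compactly supported in $\cO$, and equal to $1$ near $\cC$. We set $v:=\curl(\chi\psi^0)$.

The kernel which expresses $\psi^0$ in terms of $\mu$ is smooth on $[0,T]\times\R^d$ away from $(0,0)$. The derivatives of $\chi$ are supported at a positive distance from $\cC$, which contains the support of $\mu$. On their support, $\psi^0$ and all its space derivatives therefore tend uniformly to $0$. This gives (a) and (b). It also gives, uniformly,
\[
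\partial_tv-\nu\Delta v=\curl(\chi\Sigma)+o(1)=\mu-\nabla(\chi P)+f^\sharp+o(1),\qquad f^\sharp:=P\nabla\chi+\nabla\chi\times\Sigma.
\]
Since $\nabla\chi$ vanishes near $\cC$, the field $f^\sharp$ is given by a smooth kernel, as required in (c).
\end{proof}

The term $f^\sharp$ contains the oscillating pressure, which reaches the solids. It is smooth, but it is not small. We absorb it in a small oscillation of the whole system.

\begin{Lemm}\label{l.osc}
Let $\varepsilon_1>0$. For each admissible $\gamma$, there is a field $v^\sharp(t)\in\cD(q(t))$, of class $C^1$ in time, with $v^\sharp(0)=0$, such that $v^\sharp=o(1)$ and $\partial_tv^\sharp=O(1)$ in each $C^k(\overline\Omega)$, uniformly in $t$. Moreover
\[
\Big|\cL v^\sharp(\varphi)+\int_\Omega f^\sharp\cdot\varphi\Big|\leq(C\varepsilon_1+o(1))\|\nabla\varphi\|\quad\text{for }\varphi\in\cV(q(t)),
\]
where $C$ does not depend on $\varepsilon_1$.
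\end{Lemm}

\begin{proof}
Fix $(\lambda,t,\gamma,y)$, with $|\gamma|\leq\gamma_0$ and $y\in\overline\Omega$, and let $q=e^\gamma\bq(t)$. Project each column of $\rho_q^{-1}\cG(\lambda,t,y;\cdot)$ onto $\cH(q)$, for the scalar product with weight $\rho_q$, and approximate the projection by (F1). We obtain a matrix $\cG^\sharp$, with columns in $\cD(q)$, such that
\begin{equation}\label{e.proj}
\Big|\int_\Omega(\rho_q\cG^\sharp-\cG)^T\varphi\,dx\Big|\leq\varepsilon_1\|\nabla\varphi\|\quad\text{for }\varphi\in\cV(q),
\end{equation}
and even with $\varepsilon_1/2$ in place of $\varepsilon_1$.

The same $\cG^\sharp$ is suitable for nearby parameters. Indeed, its columns are rigid on a neighborhood of the solids, so that they remain in $\cD$. Moreover, if $q_k\to q$ and if $\varphi_k\in\cV(q_k)$ is bounded in $H^1_0$, then a subsequence converges weakly in $H^1_0$ and strongly in $L^2$ to an element of $\cV(q)$. So \eqref{e.proj} persists. A finite partition of unity now gives a smooth kernel $\cG^\sharp(\lambda,t,\gamma,y;x)$ which has these properties for all the parameters. We set
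\[
v^\sharp(t,x):=-\int_0^t\!\!\int_\Omega\cG^\sharp(\lambda,t,\gamma(t),y;x)\,\mu(s,y)\,dy\,ds.
\]
By the weak convergence of $\mu$ and the bound $|\dot\gamma|\leq1$, we have in each $C^k(\overline\Omega)$
\[
v^\sharp=o(1),\qquad\partial_tv^\sharp=-\int_\Omega\cG^\sharp(\lambda,t,\gamma(t),y;\cdot)\,\mu(t,y)\,dy+o(1).
\]
We conclude with \eqref{e.proj}, the constant $C$ being a bound for $\|\mu(t)\|_{L^1}$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{p.corr}}
We fix $\varepsilon_1$ so that $C\varepsilon_1\sqrt T\leq\eta/8$ in Lemma~\ref{l.osc}.

\step{1. The boundary condition on the stirrer.}
The field $\bU+m^0+w+v+v^\sharp$ differs from $u_K$ on $K(t)$ by
\[
Z:=\bU+m^0+v+v^\sharp-u_s.
\]
In $\{r\leq\sigma\}$, the field $Z$ is divergence-free and smooth in $x$, and $|Z|\leq CL^{1/4}$. Its space derivatives up to order two, and their time derivatives, are bounded by $L^C$.

Let $\pi(x)$ be the projection of $x$ onto the core, and let $H_s(x):=\pi(x)+s(x-\pi(x))$. The core has dimension at most $d-2$. Hence the homotopy formula for closed $(d-1)$-forms gives $Z=\curl\Xi$ near the core, where
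\[
\Xi(x):=\int_0^1DH_s(x)^T\big[Z(H_s(x))\times(x-\pi(x))\big]\,ds\quad\text{if }d=3.
\]
If $d=2$, the same formula holds without the factor $DH_s^T$. For $r\leq\sqrt a$, we have
\[
|\Xi|\leq CL^{1/4}r,\qquad|\nabla\Xi|\leq CL^{1/4},\qquad|\nabla^2\Xi|+|\partial_t\Xi|+|\partial_t\nabla\Xi|\leq L^C.
\]

Let $\chi_a:=1-\zeta(\log r/\log a)$. This function is equal to $1$ on $K(t)$ and to $0$ for $r\geq\sqrt a$, and $|\nabla^k\chi_a|\leq C/(Lr^k)$ for $k=1,2$. We set $z:=\curl(\chi_a\Xi)$. Then $z=Z$ on $K(t)$, the field $z$ is supported in $\{r\leq\sqrt a\}$, and there
\[
|z|\leq CL^{1/4},\qquad|\nabla z|\leq\frac{C}{L^{3/4}\,r}1_{r\geq a}+L^C,\qquad|\partial_tz|\leq\frac{L^C}r.
\]
It follows that
\[
\|\nabla z\|^2\leq CL^{-3/2}\int_a^{\sqrt a}\frac{dr}r+aL^C=o(1),\qquad\|z\|_{L^6}+\|\partial_tz\|_{L^{3/2}}=o(1).
\]
In particular $|\cL z(\varphi)|\leq o(1)\|\nabla\varphi\|$ for all $\varphi\in H^1_0(\Omega)$.

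\step{2. Conclusion.}
We define
\[
W:=m^0+w+v+v^\sharp-z.
\]
This field is Lipschitz and satisfies \eqref{e.W1}. We have $\sup_t\|W-m^0\|_{L^6}=o(1)$, and $W=v^\sharp$ on the solids. With \eqref{e.m0}, this gives \eqref{e.W2}. With \eqref{e.init} and $m^0(T)=0$, it gives the bounds at times $0$ and $T$.

Let $\varphi\in\cV(q(t))$ vanish on $K(t)$. We add \eqref{e.force} and the estimates of Lemmas~\ref{l.drag}, \ref{l.heat} and~\ref{l.osc}. The forces which appear in them sum to
\[
\curl\Psi-b+(b-f_\ell+f^\sharp)-f^\sharp=\curl(\Psi-\Psi_\ell).
\]
By \eqref{e.ell} and the identity $\|\curl\varphi\|=\|\nabla\varphi\|$, the first inequality in \eqref{e.W3} holds with
\[
\|\mathfrak r\|_{L^2(0,t_*)}\leq\frac\eta4+\frac\eta8+\frac\eta8+o(1).
\]
This is at most $\eta$ for small $a$. \qed

\subsection{Exact controllability}
We now fix the stirrer as in Theorem~\ref{t.approx}, and we fix $u^0$. Weak solutions are not known to be unique or to depend continuously on $\lambda$. We therefore apply the topological argument to Galerkin approximations, which also provide the existence of solutions.

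\begin{proof}[Proof of Theorem~\ref{t.main}]
\textbf{1. Consequences of Theorem~\ref{t.approx}.}
For a state $(q,u)$ with $q$ near $q_f$, we set
\[
\Theta(q,u):=\Big(\frac1{R_1}\log(qq_f^{-1}),\ \frac1{R_2}\Pi(u-u_f)\Big)\in\fg\times E.
\]
Consider a weak solution on $[0,T]$ for the control with parameter $\lambda$. Theorem~\ref{t.approx}, Lemma~\ref{l.ref}(c) and \eqref{e.targets} give
\[
q(T)=e^{\gamma(T)}e^{R_1\lambda_1}q_f,\qquad|\gamma(T)|\leq\delta_1,\qquad\|u(T)-u_f-R_2\lambda_2\|\leq R_2/4+\delta_1.
\]
Since $\delta_1$ is small with respect to $R_1$ and $R_2$, we deduce
\begin{equation}\label{e.Theta}
|\Theta(q(T),u(T))-\lambda|\leq1/2.
\end{equation}
These bounds also give $\|u(T)-u_f\|\leq\varepsilon$. Moreover, each weak solution satisfies $|\gamma(t)|\leq\min(t,\delta_1)$ on its interval of definition. This keeps the solids within $\varepsilon$ of $q^*$, and uniformly away from each other, from $\partial\Omega$ and from $\cC$. Hence (i) holds for every $\lambda\in\Lambda$. It remains to find $\lambda$ for which (ii) holds.

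\step{2. Galerkin approximations.}
Choose $\delta_3>0$ such that the solids $S_i(e^\gamma\bq(t))$ are still at a positive distance from $\cC$, from $\partial\Omega$ and from each other when
\begin{equation}\label{e.tube}
|\gamma|\leq\min(t,\delta_1)+\delta_3.
\end{equation}
For such $(t,\gamma)$ there is a volume-preserving diffeomorphism $Y(\lambda,t,\gamma)$ of $\overline\Omega$, smooth in all variables, which maps each $S_i(q_0)$ rigidly to $S_i(e^\gamma\bq(t))$ and $K(0)$ rigidly to $K(t)$. To construct it, follow up to time $t$ the flow of an extension of the velocities of the reference solids and of the stirrer. Then follow the flow of an extension, supported away from $K(t)$, of the motion $s\in[0,1]\mapsto e^{s\gamma}\bq(t)$. Note that $Y(\lambda,0,0)=\mathrm{Id}$. Let also $U_K$ be an extension of $u_K$, supported away from all these solids, with $U_K(0)=0$.

Let $\cH_0$ and $\cV_0$ be the subspaces of $\cH(q_0)$ and $\cV(q_0)$ made of the fields which vanish on $K(0)$. As in (F1), there are linearly independent smooth fields $e_1,e_2,\dots$ of $\cV_0$ whose span is dense in $\cV_0$ and in $\cH_0$. For $k\geq1$, we look for $q_k=e^{\gamma_k}\bq$ and
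\[
u_k=U_K+\sum_{j\leq k}\alpha_j(t)\varphi_j,\qquad\varphi_j:=Y(\lambda,t,\gamma_k(t))_*e_j,
\]
such that the solids move with the velocity $u_k$ and $\cR_{q_k,u_k}(\varphi_j)=0$ for $j\leq k$. Initially, $\gamma_k(0)=0$ and $u_k(0)$ is the projection of $u^0$ onto the span of $e_1,\dots,e_k$.

This is a smooth system of ordinary differential equations for $(\gamma_k,\alpha)$, with an invertible mass matrix. We solve it up to time $T$, or up to the first time when equality holds in \eqref{e.tube}. Testing against $u_k-U_K$, we see that \eqref{e.energy} holds with equality for $U=U_K$. Hence $u_k$ is bounded in $L^\infty L^2\cap L^2H^1_0$ and $\dot\gamma_k$ is bounded, uniformly in $k$ and $\lambda$. In particular, the solution cannot cease to exist for any other reason.

\step{3. Compactness.}
Consider such solutions for $k\to\infty$, with parameters $\lambda_k\to\lambda$, on a common interval $[0,t_*]$. Up to a subsequence, $\gamma_k$ converges uniformly, and so do the corresponding diffeomorphisms with all their space derivatives. For fixed $j$, the function $t\mapsto\int\rho u_k\cdot\varphi_j$ satisfies \eqref{e.weak}, so that its derivative is bounded in $L^2(0,t_*)$.

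By Ascoli's theorem and the density of the $e_j$, a subsequence of $Y^*(u_k-U_K)$ converges in $C_w([0,t_*];\cH_0)$. By the bound in $L^2H^1_0$ and Rellich's theorem, it converges strongly in $L^2((0,t_*)\times\Omega)$. Consequently $u_k\to u$ in the same two senses, and $\dot\gamma_k$ converges uniformly.

We can thus pass to the limit in \eqref{e.weak} for test fields $Y_*\sum_j\theta_j(t)e_j$, where the sum is finite. For a general test field $\varphi$, the field $Y^*\varphi$ is a limit of such sums in $H^1(0,t_*;L^2)\cap L^4(0,t_*;H^1)$. This is enough, since $u\in L^{8/3}L^4$. The inequality \eqref{e.energy} for $U=U_K$ follows by lower semicontinuity. So the limit is a weak solution starting from $(q_0,u^0)$, for the control with parameter $\lambda$.

\step{4. A uniform estimate for large $k$.}
We claim that for $k$ large and for all $\lambda\in\Lambda$, the approximation is defined on $[0,T]$, with strict inequality in \eqref{e.tube}, and satisfies
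\begin{equation}\label{e.Thetak}
|\Theta_k(\lambda)-\lambda|\leq3/4,\quad\text{where}\quad\Theta_k(\lambda):=\Theta(q_k(T),u_k(T)).
\end{equation}
Suppose first that, along a sequence $k\to\infty$ and for some $\lambda_k\to\lambda$, equality occurs in \eqref{e.tube} at a first time $t_k$. These times are bounded away from $0$, and we may assume that they converge to some $t_\infty$. On each $[0,t_*]$ with $t_*<t_\infty$, Step 3 and Theorem~\ref{t.approx} show that any limit of $\gamma_k$ satisfies $|\gamma(t)|\leq\min(t,\delta_1)$. As the $\gamma_k$ are uniformly Lipschitz, this contradicts the equality at time $t_k$.

Hence we may apply Step 3 on $[0,T]$. Since $\Pi$ has finite rank, $\Theta_k(\lambda_k)$ then converges, along a subsequence, to the value of $\Theta$ at the final state of a weak solution. A sequence violating \eqref{e.Thetak} would thus contradict \eqref{e.Theta}.

\step{5. Application of Brouwer's theorem.}
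For large $k$, the map $\Theta_k$ is continuous on $\Lambda$, by the continuous dependence of solutions of differential equations on parameters. By \eqref{e.Thetak}, the map $\lambda\mapsto\lambda-\Theta_k(\lambda)$ sends the compact convex set $\Lambda$ into itself. It has a fixed point $\lambda_k$, for which
\[
q_k(T)=q_f\quad\text{and}\quad\Pi u_k(T)=\Pi u_f.
\]
By Step 3, a subsequence of these approximations converges to a weak solution on $[0,T]$, for the control associated with some $\lambda\in\Lambda$. This solution satisfies $q(T)=q_f$ and $\Pi u(T)=\Pi u_f$. Since $u(T)\in\cH(q_f)$, our choice of $E$ gives $u(T)=u_f$ on each solid. This proves (ii), and completes the proof of Theorem~\ref{t.main}.
\end{proof}

\end{document}
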